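\documentclass[12pt,twoside]{amsart}

\usepackage{amsmath, amssymb, amsthm, enumitem}
\usepackage{hyperref}
\usepackage[margin=1.15in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\td}[1]{\widetilde{#1}}
\newcommand{\hr}{\hat r}
\newcommand{\lin}{\textnormal{lin}}
\newcommand{\les}{\lesssim}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\RCD}{RCD}

\newtheorem*{Claim1}{Claim 1}
\newtheorem*{Claim2}{Claim 2}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}

\numberwithin{equation}{section}

\title[Orbifold structure of 5-dimensional tangent flows]{On the orbifold structure of 5-dimensional tangent flows of the Ricci flow}
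\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Tangent flows of the Ricci flow are shrinking solitons that may be singular along a set of codimension 4.
We show that in dimension 5 they are smooth orbifolds outside a closed countable set, and hence outside a set of codimension 5.
The proof rests on a convexity property of the renormalized volume of the Ricci flat bubbles that form along an almost singular line.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Since Perelman's work \cite{Per}, singularities of the Ricci flow have been expected to be modeled on gradient shrinking solitons.
Bamler \cite{BamC, BamS} confirmed this in all dimensions, provided that the solitons are themselves allowed to be singular: every tangent flow is a shrinking soliton that is smooth away from a closed set of codimension 4.
In dimension 4 he showed that these solitons are smooth orbifolds with isolated singular points.
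This parallels the theory of Einstein 4-manifolds \cite{And, BKN, Tia}.

In higher dimensions, the basic open question is whether the singular set is still of orbifold type, apart from a subset of codimension 5.
The first case is dimension 5.
Here the singular set has dimension at most 1, and rectifiability results are available through the work of Fang and Li \cite{FL}.
These results still allow the singular set to be, for instance, a Cantor set of positive length near which the curvature is unbounded.
We answer the question in this dimension.

\begin{Theorem} \label{Thm_main}
Let $X$ be the time $-1$ slice of a tangent flow of a 5-dimensional Ricci flow.
Then there is a closed countable subset $Z \subset X$ such that $X \setminus Z$ is a smooth Riemannian orbifold on which the soliton potential is smooth.
The singular locus of this orbifold is a disjoint union of geodesics.
Along each of them it is modeled on $\R \times \R^4/\Gamma$ for a finite group $\Gamma \subset O(4)$ that acts freely on $S^3$.
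\end{Theorem}

Tangent flows are understood in the sense of \cite{BamS}.
So they may be taken at the singular time of a closed Ricci flow, at any point of a non-collapsed limit of such flows, or at time $-\infty$ of an ancient limit.
The theorem implies that the singular set of $X$ is a countable union of points and geodesics.
It also implies that away from $Z$ the curvature is locally bounded and tangent cones are unique.
The proof applies to split solitons in any dimension:

\begin{Theorem} \label{Thm_split}
If the time $-1$ slice of a tangent flow of an $n$-dimensional Ricci flow is the product of a soliton $X$ with the Gaussian soliton on $\R^{n-5}$, then the conclusion of Theorem~\ref{Thm_main} holds for $X$.
\end{Theorem}

The closest earlier work that we know of concerns non-collapsed limits of Einstein manifolds, whose singular sets have codimension 4 by a theorem of Cheeger and Naber \cite{CN}.
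In dimension 5, Huang and Ozuch \cite{HO} showed that the singular set of such a limit lies in countably many curves and points, and they obtained an orbifold structure away from a nowhere dense subset of these curves.
Their argument uses gap theorems for Einstein 4-orbifolds.
Tangent flows are in general not limits of Einstein manifolds, and we use neither these gap theorems nor any classification or integrability of Ricci flat ALE spaces.
We do not know whether $Z$ is discrete, and we make no claim about tangent flows in dimension $n \geq 6$ that do not split.

Let us outline the proof.
We show that any two nearby singular points $a, b$ at which the entropy is almost constant across scales are joined by an arc of orbifold points.
Between $a$ and $b$ the space looks like $\R \times \R^4/\Gamma$, except that the singular line may have been replaced by a family of small 4-dimensional bubbles.
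These can be arbitrarily small compared with the ambient curvature, so it is not enough to linearize at the flat cone.
In Section~\ref{sec_background} we construct a smooth orbifold background, from which $X$ differs by a term that is controlled by the size of the bubbles alone.
A conservation law, integrated from $a$ or $b$, removes the slowest decaying mode of this term.
In Section~\ref{sec_main} we subtract from the Bochner formula on $X$ its linearization at the background.
What remains says that $\mu(s)/s^3$ is almost convex, where $s$ is the distance from $a$ and $\mu(s) \geq 0$ is a multiple of the renormalized volume of the bubble.
As the bubbles vanish at both ends, they must vanish everywhere.

Several ingredients are taken from earlier work.
The renormalized volume and its sign are due to Biquard and Hein \cite{BH}.
The version of the Bochner formula that we use underlies Colding's monotonicity formulas \cite{Col}.
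The conformal change in Subsection~\ref{subsec_conformal} is due to Zhang \cite{Zha}.
The comparison of an almost symmetric solution with a model solution in DeTurck's gauge \cite{DeT} is used, in a parabolic setting, by Bamler and Kleiner \cite{BK}.

\section{Preliminaries}

\subsection{Singular shrinkers and their blow-up limits}
We write $z = (y,x) \in \R \times \R^4$ and $r = |x|$, and we denote the Euclidean metric by $\delta$.
If $\Gamma \subset O(4)$ is finite and acts freely on $S^3$, then we set $\CC_\Gamma := \R \times \R^4/\Gamma$ and call $\{ x = 0 \}$ its \emph{axis}.

\begin{Definition}
A \textbf{singular space} is a complete, locally compact metric space $X$ with an open and dense subset $\RR$, which is a smooth Riemannian 5-manifold $(\RR, g)$, such that:
\begin{enumerate}[label=(\arabic*)]
\item The distance on $\RR$ is the length metric of $g$.
\item Compact subsets of $X \setminus \RR$ have Minkowski dimension at most $1$.
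\item We have $C^{-1} s^5 \leq |B(p,s) \cap \RR| \leq C s^5$ for $s \leq 1$, locally uniformly in $p$.
\end{enumerate}
It is a \textbf{singular shrinker} if $\Ric + \nabla^2 f = \frac12 g$, $R + |\nabla f|^2 = f$ and $R \geq 0$ on $\RR$.
\end{Definition}

Note that $X \setminus \RR$ has zero capacity and that $f$ is locally Lipschitz.
The next proposition contains everything that we need to know about tangent flows.

\begin{Proposition} \label{Prop_structure}
The space $X$ in Theorem~\ref{Thm_main} or \ref{Thm_split} is a singular shrinker with the following properties.
\begin{enumerate}[label=(\alph*)]
\item With the measure $e^{-f} dg$ it is an $\RCD(\frac12, \infty)$ space.
\item If the points $p_i$ stay in a compact set and $s_i \to 0$, then a subsequence of $(X, s_i^{-1} \dist, p_i)$ converges to a Ricci flat singular space $X_\infty$, which is an $\RCD(0,5)$ space with Euclidean volume growth.
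The convergence holds in the pointed Gromov-Hausdorff sense and is smooth on the regular part of $X_\infty$.
This part consists exactly of the points with Euclidean tangent cones.
We call $X_\infty$ a \textbf{blow-up limit}.
\item On $X$ and on each blow-up limit there is a function $\Theta(p,s) \in (0,1]$ that is non-increasing in $s$ and passes to the limit in (b).
On a blow-up limit, $\Theta(p,\infty)$ is independent of $p$, and if $\Theta(p,s) = \Theta(p,\infty)$ for some $s$, then the limit is a metric cone with vertex $p$.
On the axis of $\CC_\Gamma$ we have $\Theta \equiv 1/|\Gamma|$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We use the following results of \cite[Section~2]{BamS}.
The time $-1$ slice of a tangent flow is a singular shrinker.
Pointed parabolic rescalings of the flow subconverge, in the sense of \cite{BamC}, to another non-collapsed limit flow.
This convergence is smooth on the regular part and the pointed Nash entropy $\mathcal N_p(\tau)$ passes to the limit.
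A point is regular if and only if its tangent flows are Euclidean.
A limit flow with vanishing scalar curvature is static and is modeled on a Ricci flat singular space.
If in addition $\mathcal N_p$ is constant, then this space is a cone with vertex $p$.

Since $0 \leq R \leq f$, the limit flows that arise in (b) have vanishing scalar curvature.
Set $\Theta(p,s) := \exp \mathcal N_p(s^2)$.
The function $\mathcal N_p(\tau)$ is non-increasing, its limit at infinity does not depend on $p$, and $\tau \mathcal N_p(\tau)$ is concave.
So it is constant once it attains its infimum.
This gives (c).

For (a) we argue as in \cite{Hon}.
The heat flow of the soliton gives a Markov semigroup $P_t$ on $X$ that solves $\partial_t u = \triangle_f u$ on $\RR$.
By the axioms of a metric flow, it maps bounded functions to Lipschitz functions.
As $X \setminus \RR$ has zero capacity, $P_t$ is the heat semigroup of the Dirichlet form $\int |\nabla u|^2 e^{-f} dg$.
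As $|\nabla P_t u|$ is bounded, the Bochner formula on $\RR$ yields $|\nabla P_t u|^2 \leq e^{-t} P_t |\nabla u|^2$.
Moreover, a function with $|\nabla u| \leq 1$ on $\RR$ is 1-Lipschitz.
So (a) follows from \cite{AGS}.
The same argument, with the dimensional term retained, shows by \cite{EKS} that the static limits are $\RCD(0,5)$ spaces.
Heat flows on $\RCD$ spaces are stable under measured Gromov-Hausdorff convergence, so the static limit is modeled on the Gromov-Hausdorff limit.
This gives (b).

In the setting of Theorem~\ref{Thm_split}, we apply this discussion to $X \times \R^{n-5}$ and drop the Euclidean factor.
\end{proof}

By a diagonal argument, tangent cones of blow-up limits are again blow-up limits.

\begin{Lemma} \label{Lem_two_vertices}
A blow-up limit that is a cone with respect to two distinct vertices is isometric to some $\CC_\Gamma$.
The same holds for any tangent cone of a conical blow-up limit at a point other than the vertex.
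\end{Lemma}

\begin{proof}
In both cases the space is the product of $\R$ with a cone.
Its singular set is invariant under translations and dilations and has dimension at most 1, so it lies in the axis.
Hence the link is a closed 3-manifold with $\Ric = 2g$.
\end{proof}

\subsection{The Poisson equation}
In the following lemma, $B$ is either a small ball in $X$ whose center lies in a fixed compact set, or any ball in a blow-up limit, in which case $f = 0$.
Its radius is denoted by $s$ and the constants do not depend on $s$.

\begin{Lemma} \label{Lem_Poisson}
If $u \in W^{1,2}(B)$ and $\triangle_f u = h$ is Lipschitz, then on $\frac12 B$
\[ |\nabla u| \leq C \big( s^{-1} \sup |u| + s \sup |h| + s^2 \sup |\nabla h| \big). \]
Moreover, $\nabla^2 u$ is locally in $L^2$ and the Bochner formula for $u$ can be integrated by parts as on a smooth manifold.
The Dirichlet Green's function of $B$ satisfies $G \leq C \dist^{-3}$ and $|\nabla G| \leq C \dist^{-4}$ on $\frac12 B \times \frac12 B$.
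\end{Lemma}

\begin{proof}
The measure is locally doubling and a local Poincar\'e inequality holds by \cite{Raj}.
So De Giorgi-Moser theory applies.
It gives the bound on $G$ and shows that $u$ is H\"older continuous with some exponent $\alpha > 0$.
By the Caccioppoli inequality, $\int_{B(p,t)} |\nabla u|^2 \leq C t^{3+2\alpha}$ for small $t$.
The singular set can be covered locally by $O(t^{-1-\alpha})$ balls of radius $t$.
So there are cutoff functions $\zeta_t \to 1$ that vanish near the singular set and satisfy $\int (1 + |\nabla u|^2) |\nabla \zeta_t|^2 \to 0$.
Inserting them into the Bochner formula shows that $\nabla^2 u \in L^2_{\textnormal{loc}}$ and that the usual differential inequality for $|\nabla u|$ holds weakly across the singular set.
Moser iteration now gives the bounds on $\nabla u$ and $\nabla G$.
\end{proof}

\subsection{A conformal change} \label{subsec_conformal}
We will work near a point $a$, on scales that tend to zero.
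After rescaling and subtracting $f(a)$ from $f$, we have $\Ric + \nabla^2 f = \lambda g$, $|\nabla f|^2 \leq C \lambda$ and $\triangle_f f = 2\lambda (c_0 - f)$, where $c_0$ is bounded.
The metric $e^{-2f/3} g$ then solves the system
\begin{equation} \label{eq_system}
 E(g,f) := \Ric - \tfrac13 df \otimes df - V(f) g = 0, \qquad H(g,f) := \triangle f - \tfrac92 V'(f) = 0,
\end{equation}
where $V(f) = \lambda e^{2f/3} (1 + \frac23 (c_0 - f))$.
From now on $g$ denotes this conformal metric.
Its Laplacian is $e^{2f/3}$ times the original operator $\triangle_f$, so Lemma~\ref{Lem_Poisson} applies to it.
On the scales that we consider, the conformal factor tends to $1$.
For any pair $(g,f)$, the Bianchi identity gives
\begin{equation} \label{eq_Bianchi}
 \Div \big( E - \tfrac12 (\tr E) g \big) = - \tfrac13 H \, df.
\end{equation}

\subsection{The renormalized volume of a bubble}
The following is a version of the theorem of Biquard and Hein \cite{BH}.
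We include a proof, because we need it in an arbitrary gauge and on singular spaces.
Let $R'(w) = \Div \Div w - \triangle \tr w$ be the linearized scalar curvature on $\R^4$ and let $\omega := |S^3|$.

\begin{Lemma} \label{Lem_bubble}
Let $\R \times N$ be a blow-up limit.
Suppose that the complement of a compact subset of $N$ is identified with $\{ r > r_0 \}/\Gamma$ and that $g_N = \delta + w + O(r^{-5})$ there.
Here $w = O(r^{-5/2})$ is a smooth $\Gamma$-invariant tensor on $\R^4$, and both estimates may be differentiated.
Let $\mathcal V(t)$ be $|\Gamma|$ times the volume enclosed by $\{ r = t \}$ and set
\[ \mu(N) := - 4 \lim_{t \to \infty} \Big( \mathcal V(t) - \int_{r < t} (1 + \tfrac12 \tr w) \Big) + \frac13 \int_{\R^4} r^2 R'(w). \]
Then $\mu(N) \geq 0$, with equality only if $N$ is isometric to $\R^4/\Gamma$.
\end{Lemma}

\begin{proof}
A bar denotes the mean over spheres.
Let $\alpha(r)$ and $\tau(r)$ be the means of $w_{rr}$ and of the tangential trace of $w$, and set $q := \frac13 (r\tau)' - \alpha$.
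Then $\overline{R'(w)} = -3 r^{-3} (r^2 q)'$.
Since $N$ is scalar flat, $R'(w) = O(r^{-7})$.
As $r^2 q \to 0$, we get $q = O(r^{-5})$.
We also get $\int r^2 R'(w) = 6 \omega \int_0^\infty r^3 q \, dr$.
Using $\int_0^t r^3 q \, dr = \frac13 t^4 \tau(t) - \int_0^t r^3 (\alpha + \tau) dr$, we obtain for $\mu = \mu(N)$
\begin{equation} \label{eq_mu_volume}
 \mu = \omega r^4 (1 + \tfrac23 \tau) - 4 \mathcal V(r) + O(r^{-1}).
\end{equation}

By Lemma~\ref{Lem_Poisson}, applied to $\R \times N$, the Green's function of $N$ is $O(\dist^{-2})$.
So there is a solution of $\triangle u = 8$ on $N$ with $u = r^2 + \psi$ and $\psi = O(r^{-1/2})$.
The divergence theorem gives
\[ 8 \mathcal V(r) = \omega r^3 \big( 2r + r (\tau - \alpha) + \bar\psi' \big) + O(r^{-1}). \]
Together with (\ref{eq_mu_volume}) and the bound on $q$, this implies
\[ \bar\psi' = r (\tfrac13 \tau + \alpha) - \frac{2\mu}{\omega r^3} + O(r^{-4}), \qquad \bar\psi = \tfrac13 r^2 \tau + \frac{\mu}{\omega r^2} + O(r^{-3}). \]
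So $Q := |\nabla u|^2 - 4u = O(r^{-1/2})$ has mean
\[ \bar Q = - 4 r^2 \alpha + 4 r \bar\psi' - 4 \bar\psi + O(r^{-3}) = - \frac{12 \mu}{\omega r^2} + O(r^{-3}). \]
We integrate $\frac12 \triangle Q = |\nabla^2 u - 2 g_N|^2$ against a radial cutoff function whose scale tends to infinity, and find
\[ 12 \mu = |\Gamma| \int_N |\nabla^2 u - 2 g_N|^2. \]

Suppose that $\mu = 0$.
Then $Q \equiv 0$, so $\sqrt u$ is 1-Lipschitz, and the divergence theorem shows that $|\{ u < t^2 \}| = \omega t^4 / (4|\Gamma|)$ for all $t > 0$.
Hence $u$ vanishes at some point $p$ and $B(p,t) \subset \{ u < t^2 \}$.
So equality holds in the Bishop-Gromov inequality at $p$, and $N$ coincides with its asymptotic cone.
\end{proof}

\section{A smooth background along an almost singular line} \label{sec_background}
In this section and the next, we consider singular points $a_i \neq b_i$ in a compact subset of $X$ such that $\ell_i := \dist(a_i, b_i) \to 0$ and such that, for some $L_i \to \infty$,
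\begin{equation} \label{eq_pinching}
 \Theta(p, 0) - \Theta(p, L_i \ell_i) \longrightarrow 0 \qquad \text{for} \quad p = a_i, b_i.
\end{equation}
We pass to subsequences freely and usually drop the index $i$.
By Lemma~\ref{Lem_two_vertices}, the blow-up limit at $a$ and at scale $\ell$ is a cone $\CC = \CC_\Gamma$.
The group $\Gamma$ is non-trivial, because $a$ is singular.
Set $\theta := 1/|\Gamma|$ and $D := \dist(\cdot, \{ a, b \})$.
Let $\eta \in (0, \theta^2)$ be a small constant, to be chosen below.

\begin{Definition}
For $\kappa > 0$ let $\rho := \kappa \max \{ D, \kappa^8 \}^{7/8}$.
A \textbf{$\kappa$-chain} is a sequence of points $a = p_0, \ldots, p_k = b$ in $\{ D \leq \ell \}$ such that
\[ \Theta(p_j, \rho(p_j)) \leq \theta + \eta, \qquad \dist(p_j, p_{j+1}) \leq \rho(p_j). \]
We always take a $\kappa$-chain with as few points as possible.
\end{Definition}

So $\rho$ is an upper bound for the size of the bubbles.
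The definition is scale invariant if $\kappa^8$ is regarded as a length.
What matters about the exponent is that $\rho^4$ grows like $D^{7/2}$ and that $3 < \frac72 < 4$.

\begin{Lemma} \label{Lem_straight}
For every $\eps' > 0$ the following holds if $\eta$ is small and $i$ is large.
Let $p$ be a point of a $\kappa$-chain with $\kappa^8 \leq \eta \ell$ and let $\rho(p) \leq s \leq \ell$.
Then $(X, s^{-1} \dist, p)$ is $\eps'$-close to $\CC$, in the sense of Proposition~\ref{Prop_structure}(b), and all points of the chain in $B(p, s/\eps')$ lie within $\eps' s$ of the axis.
\end{Lemma}

\begin{proof}
Consider a limit of such rescalings with $\eta \to 0$ and $i \to \infty$.
On this limit $\Theta \geq \theta$, by monotonicity and because this holds on $\CC$.
Since $\kappa^8 \leq \rho(p) \leq s$, we have $\rho(q) \leq s + s^{1/8} \dist(p,q)^{7/8}$.
So every point of the chain that stays at bounded distance converges to a vertex.
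There are at least two distinct such vertices, as the chain joins $a$ to $b$.
So the limit is $\CC_{\Gamma'}$ with $|\Gamma'| = |\Gamma|$.
There are finitely many such cones.
By continuity in $s$, we obtain the same one as for $s = \ell$.
\end{proof}

We now describe the main result of this section.
Given a length $\bar\ell$, let $d(y)$ be a smoothing of $\min \{ y, \bar\ell - y \}$ at its own scale, and consider the \emph{tube}
\[ \Omega := \{ y_1 < y < \bar\ell - y_1, \ r < c \, d(y) \} \subset \R^5, \qquad y_1 = C \kappa^8. \]
On $\Omega$ we use the functions
\[ \rho := \kappa d^{7/8}, \qquad \hr := (r^2 + \rho^2)^{1/2}, \qquad \varpi := \rho / \hr. \]
We write $T = O_*(A)$ if $|\partial^j T| \leq C_j A \hr^{-j}$ for all $j$.
Constants, including those implicit in the symbol $\les$, do not depend on $i$ or $\kappa$.

\begin{Proposition} \label{Prop_background}
If $\eta$ is small enough, then for large $i$ and any $\kappa$-chain with $\kappa^8 \leq c \ell$, there is a tube $\Omega$, with $\bar\ell$ comparable to $\ell$, and a smooth $\Gamma$-invariant pair $(g_o, f_o)$ on $\Omega$ such that:
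\begin{enumerate}[label=(\alph*)]
\item $(y,x)$ are Fermi coordinates of $g_o$ along the axis and $|\partial^j g_o| + |\partial^j f_o| \leq C_j d^{-j}$ for all $j$.
In particular $g_o = \delta + O(r^2/d^2)$.
\item The quotient by $\Gamma$ of the \textbf{neck} $\Omega \cap \{ r > C \rho \}$ is embedded in $\RR$.
It surrounds a subset of $X$, the \textbf{core}.
The part of the core near the parameter $y$ lies within $C \rho(y)$ of a point of the chain at which $D$ is comparable to $d(y)$.
\item On the neck, $g - g_o = O_*(\varpi^3)$ and $f - f_o = O_*(\varpi^{5/2} \hr / d)$.
\end{enumerate}
\end{Proposition}

It will be essential that the exponents in (c) exceed $2$, which is the decay rate of the Schwarzschild metric.
We first obtain the exponent $7/4$ from the maximum principle.

\begin{Lemma} \label{Lem_first_background}
Assertions (a) and (b) of Proposition~\ref{Prop_background} hold for a pair $(g_o, f_o)$ with the following properties.
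There is an invariant extension $(\td g, \td f)$ of $(g,f)$ from the neck to $\Omega$ with $d \td f = O_*(1/d)$ and
\[ (w, \varphi) := (\td g - g_o, \td f - f_o) = O_*(\varpi^{7/4}). \]
Moreover,
\begin{equation} \label{eq_DeTurck}
 E(g_o, f_o) = \tfrac12 \mathcal L_W g_o, \qquad H(g_o, f_o) = 0,
\end{equation}
where $W = - \Div w + \frac12 \nabla \tr w + O_*(\varpi^{7/2} / \hr)$.
\end{Lemma}

\begin{proof}
Let $\eps > 0$ be a small constant and apply Lemma~\ref{Lem_straight} with $\eps' \ll \eps$.
This determines $\eta$.
Until the last step, constants are independent of $\eps$.

\medskip
\textit{Step 1: Filling in the core. \quad}
The chain has as few points as possible, so at the scale $\rho$ it advances along the axis in one direction.
By induction on the scale, it crosses each ball $B(p_j, s)$ with $\rho(p_j) \leq s \leq \frac12 D(p_j)$ once, and stays close to the axis.
Any two overlapping charts from Lemma~\ref{Lem_straight} of comparable scale differ by a map that is close to an isometry of $\CC$.
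So the functions $|x|$ of these charts can be glued, by a partition of unity, to a function $r$.
On $\{ \rho \leq r \leq 4\rho \}$ we adjust the charts by isometries, one after another, and interpolate to obtain a single chart.
There we interpolate between $g$ and $\delta$, and between $f$ and a function of $y$, and then we fill in the axis.
The gradient flow of $r$ retracts the region $\{ \rho \leq r \leq \eps D \}$ into this chart, so the $\Gamma$-cover extends to that region.

This gives a manifold with a $\Gamma$-action and an invariant pair $(\td g, \td f)$.
We smooth $D$ at the scale $r + \rho$ and set, for the purposes of this proof, $d := \eps D$, $\rho := \kappa D^{7/8}$, $\hr := (r^2 + \rho^2)^{1/2}$ and $\td M := \{ \hr \leq d \}$.
Then $\td M$ is compact and $(\td g, \td f)$ solves (\ref{eq_system}) where $\hr \geq 5\rho$.
At the scale $\hr$, the triple $(\td g, \td f, \hr)$ is $C\eps$-close to its Euclidean model in $C^{10}$, and all higher derivatives are bounded.
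The $j$th derivatives of $\log d$ and $\log \rho$ are $O(\eps \hr^{1-j}/d)$.
It follows that
\begin{equation} \label{eq_barriers}
 \triangle \varpi^{7/4} \leq - c \hr^{-2} \varpi^{7/4}, \qquad \triangle \phi_1 \leq - c \hr^{-2} \phi_1, \qquad \triangle \phi_2 \leq - c \hr^{-1} d^{-3},
\end{equation}
where $\phi_1 := \hr^{-1/2} d^{-3/2}$ and $\phi_2 := d^{-2} (2 - \hr/d)$.

\medskip
\textit{Step 2: Solving (\ref{eq_DeTurck}). \quad}
Let $W := \tr_{g_o} (\nabla^{g_o} - \nabla^{\td g})$ be DeTurck's vector field.
In terms of $\mathbf w = (w, \varphi)$, the system (\ref{eq_DeTurck}) reads $\triangle_{\td g} \mathbf w = F_0 + F(\mathbf w)$.
Here $F_0 = O(\eps \hr^{-2})$ is supported in $\{ \hr \leq 5 \rho \}$ and $F(0) = 0$.
With respect to scale invariant norms, $F : C^{2,1/2} \to C^{0,1/2}$ has Lipschitz constant $C(\eps + \Vert \mathbf w \Vert)$.
We multiply the right-hand side by a cutoff function that equals $1$ on $\{ \hr \leq d/2 \}$ and is supported in $\{ \hr \leq 3d/4 \}$, and we impose zero boundary values.
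By (\ref{eq_barriers}) and Kato's inequality, $|\triangle \mathbf w| \leq \hr^{-2} \varpi^{7/4}$ implies $|\mathbf w| \les \varpi^{7/4}$.
So interior Schauder estimates and the contraction principle give an invariant solution of size $C \eps \varpi^{7/4}$.
Higher derivative bounds follow from elliptic regularity.

\medskip
\textit{Step 3: Regularity at the scale $d$. \quad}
We work on $\{ \hr \leq d/2 \}$, with respect to $g_o$.
By (\ref{eq_Bianchi}) and (\ref{eq_DeTurck}) we have $\triangle W + \Ric(W) = 0$.
So the Bochner formulas for $|W|^2$ and $|\nabla f_o|^2$ contain the good terms $2 |\nabla W|^2$ and $2 |\nabla^2 f_o|^2$.
In the equation for $\triangle {\Rm}$, the term $\mathcal L_W g_o$ contributes $\nabla_W {\Rm} + {\Rm} * \nabla W$.
The term $df_o \otimes df_o$ contributes $\nabla^2 f_o * \nabla^2 f_o + {\Rm} * df_o * df_o$.
Hence, for a large constant $K$, the function $P := |{\Rm}| + K (|W|^2 + |\nabla f_o|^2)$ satisfies
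\[ \triangle P \geq - |W| \, |\nabla P| - C P^2 - C \lambda^2. \]
We know that $P \les \eps \hr^{-2}$, $|W| \les \eps / \hr$ and $\lambda \leq \eps d^{-2}$.
So (\ref{eq_barriers}) persists for $g_o$ and with the drift term included.
The maximum principle, applied to $P / \phi_1$, gives $P \les \eps \phi_1$.
Therefore $P^2 \les \eps^2 \hr^{-1} d^{-3}$, and comparison with $\phi_2$ gives $P \les \eps d^{-2}$.

Balls of radius $cd$ have volume at least $c' d^5$, since they contain regions on which $\hr$ is comparable to $d$.
So the injectivity radius is at least $cd$.
Bootstrapping the equations for $g_o, f_o, W$ in harmonic coordinates bounds all their derivatives at the scale $d$.

\medskip
\textit{Step 4: Coordinates. \quad}
The fixed set of $\Gamma$ is a geodesic of $g_o$.
Two nearby fixed points are joined by a fixed geodesic, so the normal exponential map is injective up to the radius $cd$.
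In the resulting Fermi coordinates $\Gamma$ acts linearly.
As $g_o$ is close to $g$ where $\hr$ is comparable to $d$, the arclength measured from the nearer end is comparable to $D$.
We now fix $\eps$.
Then the functions $d, \rho, \hr$ used above are comparable to those on $\Omega$.
\end{proof}

Next, we record two conservation laws.
Let $\alpha \in \{ \frac74, \frac52 \}$ and suppose that $(g_o, f_o)$ satisfies assertions (a) and (b).
Let $\mathbf w = (w, \varphi) = O_*(\varpi^\alpha)$ be an invariant pair on $\Omega$ such that on the neck
\[ g = g_o + w + O_*(\varpi^{2\alpha}), \qquad f = f_o + \varphi. \]
If $\alpha = \frac52$, then we also assume that $\varphi = O_*(\varpi^\alpha \hr / d)$.
For any expression $\mathcal I(g,f)$, we denote by $\mathcal I_o$ its value at $(g_o, f_o)$, and by $\mathcal I^\lin$ the sum of $\mathcal I_o$ and its first variation in the direction $\mathbf w$.
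Note that $\mathcal I^\lin$ is defined on all of $\Omega$.
Set
\[ \Sigma := E^\lin - \tfrac12 (\tr E^\lin) g_o, \qquad \sigma := H^\lin. \]
Since $E$ and $H$ vanish on the neck, Taylor's theorem gives
\begin{equation} \label{eq_source_bound}
 \Sigma, \ \sigma = O_*(\varpi^{2\alpha} \hr^{-2}) \qquad \text{on} \quad \Omega.
\end{equation}
For a field $T$ on $\Omega$, let $|T|^\sharp(y)$ be the supremum of $|T|$ over all points whose axial coordinate is within $C\rho$ of $y$.
The axial coordinate may be taken to be $y$ or $|z|$.
Integrals over $X$ will always be multiplied by $|\Gamma|$.

\begin{Lemma} \label{Lem_conservation}
We have $|\partial^j E_o| + |\partial^j H_o| \les (\rho/d)^{\alpha - 1/4} d^{-2-j}$ for each $j$.
For every vector field $Y$ and every invariant function $\Psi$ with compact support in $\Omega$,
\begin{align}
 \Big| \int \big( \langle \Sigma, \nabla Y \rangle - \tfrac13 \sigma \, df_o(Y) \big) dg_o \Big| &\les \int (\rho/d)^{2\alpha - 1/4} d \, |Y|^\sharp dy, \label{eq_conservation} \\
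 \Big| \int \sigma \Psi \, dg_o \Big| &\les \int A \big( |\nabla \Psi|^\sharp + d^{-1} |\Psi|^\sharp \big) dy. \label{eq_flux}
\end{align}
Here $A = \rho^3$ if $\alpha = \frac74$, and $A = \rho^4/d$ if $\alpha = \frac52$.
\end{Lemma}

\begin{proof}
All derivatives of $E_o$ and $H_o$ are bounded at the scale $d$.
On $\{ r \geq t \}$, for $t \geq C\rho$, both are $O((\rho/t)^\alpha t^{-2})$.
Polynomial extrapolation along rays bounds them on $\{ r \leq t \}$ by $C_k ((\rho/t)^\alpha t^{-2} + (t/d)^k d^{-2})$, for any $k$.
Take $t = d (\rho/d)^\beta$ with $\beta$ small and then $k$ large, and interpolate for the derivatives.
This proves the first assertion.

Linearizing (\ref{eq_Bianchi}) shows that $\Div \Sigma + \frac13 \sigma \, df_o$ is bounded by a multiple of $(|E_o| + |H_o|) |\nabla \mathbf w| + |\nabla E_o| |w|$.
Integration over the slices gives (\ref{eq_conservation}).

For (\ref{eq_flux}), extend $\Psi$ from the neck to the core of $X$, with local Lipschitz constant $C |\nabla \Psi|^\sharp$.
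Consider the density $\mathcal I := (\nabla \Psi \cdot \nabla f + \frac92 V'(f) \Psi) dg$.
Then $\int_X \mathcal I = 0$, while
\[ \int_\Omega \mathcal I^\lin = - \int_\Omega \big( \sigma + \tfrac12 H_o \tr w \big) \Psi \, dg_o. \]
On the neck,
\[ |\mathcal I - \mathcal I^\lin| \les \big( \varpi^\alpha |\nabla \varphi| + \varpi^{2\alpha} d^{-1} \big) |\nabla \Psi| + \varpi^{2\alpha} d^{-2} |\Psi|. \]
The core of $X$ and the rest of $\Omega$ have volume $O(\rho^4)$ per unit length.
There we bound $\mathcal I$ and $\mathcal I^\lin$ separately, using $|\nabla f| \les 1/d$.
Subtracting the two identities gives (\ref{eq_flux}).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_background}]
We start with the background from Lemma~\ref{Lem_first_background}, so $\alpha = \frac74$.
By (\ref{eq_source_bound}), on each slice
\begin{equation} \label{eq_first_moment}
 \int (|\Sigma| + |\sigma|) dx \les \rho^2, \qquad \int \hr (|\Sigma| + |\sigma|) dx \les \rho^3.
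\end{equation}
Let $\zeta = \zeta(r/d)$ be a cutoff function that equals $1$ on the inner half of the tube.

\begin{Claim1}
If $\xi(y)$ is supported in an interval on which $d$ varies by a bounded factor, then for every component $S$ of $\Sigma$, and for $S = \sigma$,
\[ \Big| \int \xi \zeta S \, dz \Big| \les \int \rho^3 \big( |\xi'|^\sharp + d^{-1} |\xi|^\sharp \big) dy. \]
\end{Claim1}

\begin{proof}
For $\sigma$ this follows from (\ref{eq_flux}).
For a component of $\Sigma$ with at least one index in the $x$-direction, apply (\ref{eq_conservation}) to $Y = \xi \zeta x_j \partial_k$, where $\partial_k$ is any coordinate field.
Apart from the desired component, all terms contain a factor $r$ and are controlled by (\ref{eq_first_moment}).

It remains to treat $\Sigma_{yy}$.
By symmetry we may assume that $d$ is comparable to $y$ on the support of $\xi$.
Let $h(y) := - \int_y^\infty \xi$, multiplied by a cutoff function that passes from $0$ to $1$ on $[y_1, 2y_1]$.
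Apply (\ref{eq_conservation}) to $Y = h \zeta \partial_y$ and (\ref{eq_flux}) to $\Psi = df_o(Y)$.
Since $\partial_y g_o = O(r^2/d^3)$, we obtain
\[ \Big| \int \xi \zeta \Sigma_{yy} \, dz \Big| \les \int \frac{\rho^3}{d} |\xi|^\sharp dy + \int \frac{\rho^3}{d^2} |h|^\sharp dy + \rho(y_1)^2 \int |\xi| \, dy. \]
The function $\rho^3/d$ is comparable to $\kappa^3 y^{13/8}$, and at $y_1$ it is comparable to $\rho(y_1)^2$.
So the last two terms are bounded by a multiple of the first.
\end{proof}

\begin{Claim2}
After decreasing $c$ and increasing $y_1$, we have $\mathbf w = \mathbf w_1 + \mathbf w_2$, where both terms are invariant, $|\partial^j \mathbf w_1| \les (\rho/d)^{7/4} d^{-j}$ for each $j$, and $\mathbf w_2 = O_*(\varpi^3)$.
\end{Claim2}

\begin{proof}
The principal part of the first variation of $E$ is $-\frac12 \triangle w + \frac12 \mathcal L_{\Div w - \frac12 \nabla \tr w} \, g_o$.
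So (\ref{eq_DeTurck}) and the formula for $W$ give
\[ L \mathbf w = \big( E^\lin - \tfrac12 \mathcal L_U g_o, \ \sigma \big), \qquad U = O_*(\varpi^{7/2} / \hr). \]
Here $L$ is a linear system with principal part $(-\frac12 \triangle, \triangle)$, whose coefficients are smooth at the scale $d$.
On a ball of radius $cd$ centered on the axis, $L$ has a Green's function with $|\partial_{z'}^j G(z,z')| \les |z-z'|^{-3-j}$.
Let $\mathbf w_2$ be the Green potential of the right-hand side, cut off outside a smaller ball.
Then $L(\mathbf w - \mathbf w_2) = 0$ on that ball.

Fix $z = (y,x)$ and let $t := \hr(z)$.
The region $|z' - z| \leq t/2$ contributes $O(\varpi(z)^{7/2})$ to $\mathbf w_2(z)$.
Let $G_1(z')$ be the kernel that is left when this region is cut off.
On the slice through $y'$ we have $|\partial^j G_1| \les (t + |y-y'|)^{-3-j}$.
In the terms with $E^\lin$ and $\sigma$, replace $G_1(y',x')$ by $G_1(y',0) \zeta$.
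Estimate the error by (\ref{eq_first_moment}) and the main term by Claim~1.
In the term with $U$, integrate by parts and use $\int |U| dx \les \rho^3$.
Each contribution is at most
\[ C \rho^3 \int (t + |y-y'|)^{-4} dy' \les (\rho/t)^3. \]
Interior estimates give the bounds on the derivatives of $\mathbf w_2$ and on $\mathbf w - \mathbf w_2$.
Lastly, we glue these local decompositions by a partition of unity in $y$ and average over $\Gamma$.
\end{proof}

We add $\mathbf w_1$ to the background and pass to the Fermi coordinates of the new metric.
Then $\mathbf w = O_*(\varpi^3)$.
It remains to improve $\varphi$.
Since $d \td f = O_*(1/d)$, the equation $H = 0$ on the neck gives
\[ \triangle_{g_o} \varphi = - H_o + O_* \big( \varpi^{5/2} / (\hr d) \big) \qquad \text{on} \quad \Omega. \]
The local Green potential of the last term is $O_*(\varpi^{5/2} \hr / d)$.
Its difference from $\varphi$ is smooth at the scale $d$.
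We glue as before and add this difference to $f_o$.
\end{proof}

\section{The main argument} \label{sec_main}

\subsection{Choice of a scale}
We keep the setting (\ref{eq_pinching}) and fix $\eta$ according to Proposition~\ref{Prop_background}.
Our goal is the following statement.

\begin{Proposition} \label{Prop_chains}
For large $i$ there are $\kappa$-chains with arbitrarily small $\kappa$.
\end{Proposition}

Suppose that this fails along a subsequence.
As $X$ converges to $\CC$ at the scale $\ell$, chains with any fixed value of $\kappa^8/\ell$ exist for large $i$.
So we can choose $\kappa = \kappa_i$, with $\kappa^8/\ell \to 0$, such that there is a $\kappa$-chain but no $\frac{\kappa}2$-chain.

\begin{Lemma} \label{Lem_touching}
There are points $p_*$ on these chains such that the blow-up limit at $p_*$ and at the scale $\rho(p_*)$ is not isometric to $\CC$.
After possibly exchanging $a$ and $b$, we have $D(p_*) = \dist(p_*, a)$ and $D(p_*)/\rho(p_*) \to \infty$.
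The blow-up limit at $a$ and at the scale $D(p_*)$ is $\CC$.
\end{Lemma}

\begin{proof}
If every limit at points $p_j$ of the chains, at the scale $\rho(p_j)$, were isometric to $\CC$, then we could move the chain onto the approximate axis and subdivide it.
The points $a$ and $b$ need not be moved, by (\ref{eq_pinching}).
For large $i$ this would give a $\frac{\kappa}2$-chain.
So $p_*$ exists.

Consider a blow-up limit at $a$ at any scale between $\kappa^8$ and $\ell$.
By (\ref{eq_pinching}) it is a cone with $\Theta \equiv \theta$ at the vertex.
It contains limits of chain points for which $\rho/D$ is arbitrarily small.
By scaling and compactness, there is a point $q$ other than the vertex with $\theta \leq \Theta(q,0) \leq \theta + \eta$.
By Lemma~\ref{Lem_two_vertices}, $\Theta(q,0)$ is the reciprocal of an integer, so it equals $\theta$.
Hence $q$ is a second vertex and the limit is $\CC$.
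This proves the last assertion.
It also shows that $D(p_*)/\rho(p_*)$ cannot remain bounded.
\end{proof}

We rescale so that $D(p_*) = 1$.
Then $\rho(p_*) = \kappa \to 0$.
Apply Proposition~\ref{Prop_background} and set $I := (0, \ell_\infty)$, where $\ell_\infty := \lim \bar\ell \in [2, \infty]$.
By Lemma~\ref{Lem_touching}, $(g_o, f_o)$ converges smoothly to $(\delta, 0)$ over compact subsets of $I$, and the axial coordinate of $p_*$ converges to $1$.

Fix a compact interval $J \subset I$.
In what follows, $o(1)$ denotes a quantity that tends to zero as $i \to \infty$, for fixed $J$.
Over $J$ the function $v_o := |z|^2$ satisfies
\begin{equation} \label{eq_background_errors}
\begin{gathered}
 B_o := \nabla^2 v_o - 2 g_o = o(1) r, \qquad e_o := \triangle v_o - 10 = o(1) r^2, \\
 S_o := |\nabla |z| |^2 - 1 = o(1) r^2.
\end{gathered}
\end{equation}
For $e_o$ we have used that a $\Gamma$-invariant function has no terms that are linear in $x$.

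\begin{Lemma} \label{Lem_v}
After shrinking the neck and changing its embedding, there is a function $v$ on the part of $X$ over a neighborhood of $J$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $v = |z|^2$ on the neck, and $|\nabla v|$ is uniformly bounded.
\item The function $e := \triangle v - 10$ is Lipschitz.
We have $e - e_o = o(1) \varpi^{5/2}$ on the neck and $e = o(1)$ on the core.
\item $g - g_o = O_*(\varpi^{5/2})$ and $f - f_o = O_*(\varpi^{5/2} \hr/d)$ on the whole neck.
For large $i$ the constants do not depend on $J$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Extend $|z|^2$ from the neck to a Lipschitz function $\bar v$ across the core.
Let $e$ be $e_o$ times a cutoff function that vanishes on the core and equals $1$ for $r \geq C\rho$.
By Proposition~\ref{Prop_background}(c), we have weakly
\[ \triangle \bar v = 10 + e + \Div U + h, \qquad |U| + \hr |h| \les |z| \varpi^3, \]
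where $\varpi := 1$ and $\hr := \rho$ on the core.
Cut off $U$ and $h$ outside the region under consideration and let $\psi$ solve $\triangle \psi = \Div U + h$, with zero boundary values on a large ball.
By Lemma~\ref{Lem_Poisson}, the sources within distance $cd$ of a point contribute at most $C |z| \hr \varpi^{5/2}$ to $\psi$.
The remaining sources contribute at most $C_J \kappa^3$, which is smaller for large $i$.
So $v := \bar v - \psi$ satisfies $\triangle v = 10 + e$ and $v = |z|^2 + O_*(|z| \hr \varpi^{5/2})$ on the neck.
Its gradient is bounded by Lemma~\ref{Lem_Poisson}.

The map $z \mapsto \sqrt v \, z / |z|$ is equivariant and differs from the identity by $O_*(\hr \varpi^{5/2})$.
We interpolate between this map and the identity outside a neighborhood of $J$.
On $\{ r > C \rho \}$, for large $C$, the result is a change of coordinates with the required properties.
\end{proof}

\subsection{The main convexity estimate}
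Define $w$ on the neck by $g^{-1} = g_o^{-1} - g_o^{-1} w g_o^{-1}$ and set $\varphi := f - f_o$.
We cut both off near the inner boundary of the neck, extend them by zero to $\Omega$, and shrink the neck once more.
Lemma~\ref{Lem_conservation} now applies with $\alpha = \frac52$.
In particular, on each slice
\begin{equation} \label{eq_second_moment}
 \int \big( |w|^2 + \hr^2 |\Sigma| \big) \les \int \varpi^5 \les \rho^4,
\end{equation}
and the region $r \geq K \rho$ contributes only $O(\rho^4/K)$.

Write $s := |z|$ on $\Omega$ and $s := \sqrt v$ on $X$.
Set $\nu := 1 - y/s$ on $\Omega$, so that $2 s^2 \nu$ is asymptotic to $r^2$ near the axis.
Let $\zeta = \zeta(r/d)$ be the cutoff function from before, extended by $1$ to the core.
We define a signed measure and two functions on $J$ by
\begin{gather*}
 \int \xi \, dm := \int_X \xi(s) \zeta \, dg - \int_\Omega \xi(s) \zeta \, (1 + \tfrac12 \tr w) dg_o, \\
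 M(s) := \int_{|z| = s} 2 s^2 \nu \zeta \, \Sigma(\partial_s, \partial_s), \qquad n(s) := \int_{|z| = s} \nu \zeta \, E^\lin(\partial_s, \partial_s),
\end{gather*}
and we set
\[ d\mu := - 4 \, dm - \tfrac23 M \, ds. \]
For $\chi \in C_c^\infty(J)$ let $\Vert \chi \Vert := \int (|\chi| + |\chi'| + |\chi''|)^\sharp ds$ and
\[ \chi^* := s^{-3} (s^5 \chi)'' = s^2 \chi'' + 10 s \chi' + 20 \chi. \]

\begin{Proposition} \label{Prop_convexity}
The measure $\mu$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item $|\mu|([s, s + \rho]) \les \rho^5$, with a constant that is independent of $J$ for large $i$.
\item Let $s_i$ converge to an interior point of $J$.
Then any blow-up limit at the scale $\kappa$, based at points of the core over $s_i$, has the form $\R \times N$ as in Lemma~\ref{Lem_bubble}.
In the variable $t = (s - s_i)/\kappa$, the measures $\kappa^{-5} \mu$ converge weakly to $\mu(N) dt$.
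\item For all $\chi \geq 0$ we have $\int \chi^* d\mu \geq - o(\kappa^4) \Vert \chi \Vert$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Assertion (a) follows from (\ref{eq_second_moment}) and the volume bound for the core.
Fix $\chi \geq 0$ and set $\Psi := \chi(s) \zeta$ and $\beta := \frac13 s^2 (5\chi + s\chi')$.
We call a term \emph{negligible} if it is $o(\kappa^4) \Vert \chi \Vert$.

\begin{Claim1}
Up to a negligible term,
\[ \int_\Omega \Psi E^\lin(\nabla v_o, \nabla v_o) \, dg_o = - \frac23 \int \chi^* M \, ds + 12 \int \beta n \, ds. \]
\end{Claim1}

\begin{proof}
Let $h(s) := - \int_s^\infty \beta$ and consider the vector fields
\[ Y_1 := \tfrac13 s^2 \chi \, z, \qquad Y_2 := h \, \partial_y + s \beta \nu \, \partial_s. \]
We first show that the Euclidean integrals $\int \zeta \langle \Sigma, \partial Y_k \rangle dz$ are negligible.
For this we apply (\ref{eq_conservation}) and (\ref{eq_flux}) to $\zeta Y_k$, after cutting off $Y_2$ on $[y_1, 2y_1]$.

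Over $J$, the $x$-components of $Y_k$ are $O(r)$ and $g_o - \delta = o(1) r^2$.
So replacing $g_o$ by $\delta$ changes the integrand by $o(1) r^2 |\Sigma|$ times the coefficients of $Y_k$ and their first derivatives.
This is negligible by (\ref{eq_second_moment}).
Where $\zeta$ is not constant we have $\Sigma = O(\kappa^5)$.
The term with $\sigma$ is negligible by (\ref{eq_flux}), since $df_o \to 0$.
The right-hand side of (\ref{eq_conservation}) is $O(\kappa^{19/4}) \Vert \chi \Vert$.

To the left of $J$ we have $Y_2 = h \partial_y$ with a constant $|h| \les \Vert \chi \Vert$.
There the same terms contribute at most
\[ C \Vert \chi \Vert \Big( \rho(y_1)^2 + \int_{y_1}^{\inf J} \Big( \eps_i(y) \frac{\rho^4}{d^3} + (\rho/d)^{19/4} d \Big) dy \Big). \]
Here $\eps_i(y)$ is the scale invariant $C^3$-distance of $(g_o, f_o)$ from $(\delta, 0)$.
It is uniformly bounded and tends to zero for each $y$.
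Moreover, $\rho^4/d^3 \les \kappa^4 y^{1/2}$ and $\rho(y_1)^2 \les \kappa^{16}$.
So this contribution is negligible, by dominated convergence.

The rest is a Euclidean computation.
Write $\Sigma_{ss} = \Sigma(\partial_s, \partial_s)$ and note that $E^\lin_{ss} = \Sigma_{ss} - \frac13 \tr \Sigma$.
Using $s \nabla \nu = (1 - \nu) \partial_s - \partial_y$, we find
\begin{align*}
 \chi E^\lin(z,z) + \langle \Sigma, \partial Y_1 \rangle &= \beta \Sigma_{ss}, \\
 \langle \Sigma, \partial Y_2 \rangle &= \beta \Sigma_{ss} + \nu \big( s \beta' \Sigma_{ss} + \beta (\tr \Sigma - \Sigma_{ss}) \big) \\
 &= \beta \Sigma_{ss} + \nu (s \beta' + 2 \beta) \Sigma_{ss} - 3 \beta \nu E^\lin_{ss}.
\end{align*}
Since $s \beta' + 2\beta = \frac13 s^2 \chi^*$ and $\nabla v_o = 2z + o(1) r^2$, the claim follows.
\end{proof}

On $X$ set $B := \nabla^2 v - 2g$ and $S := |\nabla s|^2 - 1$.
On the core we use the conventions $B_o = 0$, $S_o = 0$ and $\varpi = 1$.

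\begin{Claim2}
Up to a negligible term,
\begin{multline} \label{eq_key}
 \int_X \Psi |B - B_o|^2 dg \leq \int \chi^* d\mu + 12 \int \beta n \, ds \\
 + C_J \int_X \big( |\chi| + |\chi'| + |\chi''| \big) \zeta \, |S - S_o| \varpi^{5/2} dg.
\end{multline}
\end{Claim2}

\begin{proof}
For any metric, the function $Q := |\nabla v|^2 - 4v = 4 s^2 S$ satisfies
\[ \tfrac12 \triangle Q = |B|^2 + \Ric(\nabla v, \nabla v) + \nabla v \cdot \nabla e + 2e, \qquad e = \triangle v - 10. \]
Multiply by $\Psi$ and integrate by parts.
Let $\Psi_1 := - 2 s \partial_s \Psi - 8 \Psi$, which is a function of $s$ where $\zeta = 1$, and use that $\int e \Psi_1 = - \int (\nabla \Psi_1 \cdot \nabla v + 10 \Psi_1)$.
We find that the sum of the following densities has integral zero:
\begin{align*}
 \mathcal I_1 &:= \Psi |B|^2 dg, \\
 \mathcal I_2 &:= \Psi E(\nabla v, \nabla v) \, dg, \\
 \mathcal I_3 &:= \Psi \big( \tfrac13 (\nabla f \cdot \nabla v)^2 + V(f) |\nabla v|^2 \big) dg, \\
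 \mathcal I_4 &:= - \big( \tfrac12 Q \triangle \Psi + \nabla \Psi_1 \cdot \nabla v + 10 \Psi_1 + e (\nabla \Psi \cdot \nabla v - 2 s \partial_s \Psi + e \Psi) \big) dg.
\end{align*}
This holds on $X$ by Lemma~\ref{Lem_Poisson}.
It also holds for $v_o$ and every smooth pair on $\Omega$, and therefore for the linearizations.
So
\[ \sum_{k=1}^4 \Big( \int_X \mathcal I_k - \int_\Omega \mathcal I_k^\lin \Big) = 0. \]
Since $v = v_o$ on the neck, all terms that are linear in $\mathbf w$ cancel there.
We estimate the four differences in turn.

On the neck write $|B|^2 = |B - B_o|^2 + 2 \langle B_o, B - B_o \rangle + |B_o|^2$.
The first summand has vanishing linearization.
By (\ref{eq_background_errors}), the Taylor remainder of the other two is $o(1) r \cdot \varpi^5 / \hr$.
On $\Omega$ minus the neck, $\mathcal I_1^\lin = o(1) \Psi$.
So the first difference is $\int_X \Psi |B - B_o|^2$, up to a negligible term.

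We have $\mathcal I_2 = 0$ on $X$.
As $\int |E_o| |w| \les \kappa^{19/4}$ on each slice, the integral of $\mathcal I_2^\lin$ is given by Claim~1.

For $\mathcal I_3$, recall that $|\nabla \varphi| \les \varpi^{5/2}$, while $|\nabla f_o|$ and $\lambda$ are $o(1)$.
So on the neck the Taylor remainder is the sum of a square and a term $o(1) \varpi^5 \Psi$.
Off the neck, both $\mathcal I_3$ and $\mathcal I_3^\lin$ are $o(1) \Psi$.
So the third difference is non-negative, up to a negligible term.

For $\mathcal I_4$, the region where $\zeta$ is not constant contributes $O(\kappa^5) \Vert \chi \Vert$.
Where $\zeta = 1$, we have $\triangle s = (8 + e - 2S)/(2s)$ and therefore
\[ \mathcal I_4 = \big( 4 \chi^* + S F - \chi e^2 \big) dg. \]
Here $F$ is a polynomial in $S$ and $e$, whose coefficients are bounded by $C_J(|\chi| + |\chi'| + |\chi''|)$.
The first summand contributes $4 \int \chi^* dm$.
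By our definition of $w$, the function $S - S_o = - w(\nabla s, \nabla s)$ is exactly linear on the neck.
So the remainder of $S F dg$ has two parts.
One is $S - S_o$ times the change of $F dg$, and by Lemma~\ref{Lem_v}(b) it is bounded by the last integrand in (\ref{eq_key}).
The other is $S_o$ times the remainder of $F dg$.
It is negligible by (\ref{eq_background_errors}), because the remainder of $e$ is $O(\varpi^5/\hr)$.
In the same way the remainder of $e^2 dg$ is $o(1) \varpi^5$.
Off the neck, these terms and their linearizations satisfy the same bounds separately.
Adding the four estimates gives (\ref{eq_key}).
\end{proof}

We can now prove (b).
Every term on the right-hand side of (\ref{eq_key}) is $O(\kappa^4) \Vert \chi \Vert$.
Taking a fixed $\chi$ that equals $1$ near $\lim s_i$, we get $\int \Psi |B - B_o|^2 \les \kappa^4$.
We also have $2 s \nabla^2 s = B + 2g - 2 ds^2$.
So, with respect to the metric $\kappa^{-2} g$, the function $t = (s - s_i)/\kappa$ satisfies $\int |\nabla^2 t|^2 = O(\kappa)$ on balls of fixed radius.
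Hence $t$ converges to a Lipschitz function on the blow-up limit, whose gradient is parallel on the regular part.
In the limiting chart $t = y$, so $|\nabla t| \equiv 1$.
As the singular set has zero capacity, $t$ is harmonic.
By the splitting theorem \cite{Gig}, in its functional form \cite{ABS}, the limit is $\R \times N$ with coordinate $t$.

The rescaled tensors $w$ converge to a tensor $w_\infty = O(r^{-5/2})$.
Since $|\nabla y| = 1$, it satisfies $(w_\infty)_{yy} = 0$.
Its restriction $w_\infty^\top$ to any slice $\{ y = \textnormal{const} \}$ describes $N$ as in Lemma~\ref{Lem_bubble}.
The rescaled tensors $\Sigma$ converge to the Euclidean linearized Einstein tensor of $w_\infty$, whose $yy$-component is $- \frac12 R'(w_\infty^\top)$.
Volumes converge and the tails are controlled by (\ref{eq_second_moment}).
So (b) follows from the definition of $\mu(N)$.

To prove (c), we show that the last two terms in (\ref{eq_key}) are negligible.
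We may assume that (b) holds on a slightly larger interval.
In every limit as in (b) we have $S \equiv 0$.
So $S \to 0$ in the mean, at the scale $\kappa$ and uniformly along $J$.
Together with the tail estimate in (\ref{eq_second_moment}), this shows that the last term is negligible.
Next, the rescaled functions $E^\lin_{ss}$ converge to the $yy$-component of the linearized Ricci tensor of $w_\infty$.
Since $(w_\infty)_{yy} = 0$, this component is
\[ \partial_y \big( \partial_j (w_\infty)_{jy} - \tfrac12 \partial_y (w_\infty)_{jj} \big). \]
Cutting off at $r = K\kappa$, we see that the average of $\kappa^{-4} n$ over any interval of length $L \kappa$ in $J$ is at most $C/K + C_K/L + o(1)$ in absolute value.
So $n$ has a primitive of size $o(\kappa^4)$.
Integration by parts shows that $\int \beta n \, ds$ is negligible.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_chains}]
Fix $0 < s_- < \frac12$ and $\frac32 < s_+ < \ell_\infty$, and let $s_* := s(p_*) \to 1$.
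Consider the piecewise linear function that is supported in $[s_-, s_+]$ and has its peak, of height $1$, at $s_*$.
Smooth its corners at $s_\pm$ at the scale $d(s_\pm)/10$, and its peak at the scale $\kappa$.
Call the result $\xi$ and apply Proposition~\ref{Prop_convexity}, for a suitable $J$, to $\chi := s^{-5} \xi$.
Then $\Vert \chi \Vert$ is bounded and $\chi^* = s^{-3} \xi''$.

Let $\R \times N$ be the blow-up limit at $p_*$ at the scale $\kappa$.
We divide assertion (c) by $\kappa^4$ and let $i \to \infty$, using (b) at the peak and (a) at the two corners.
This gives
\[ \mu(N) \leq C \Big( s_-^{1/2} + \frac{d(s_+)^{7/2}}{s_+^3 (s_+ - 1)} \Big), \]
where $C$ does not depend on $s_\pm$.
The right-hand side tends to zero as $s_- \to 0$ and $s_+ \to \ell_\infty$, whether $\ell_\infty$ is finite or not.
So $\R \times N$ is isometric to $\CC$, by Lemma~\ref{Lem_bubble}.
This contradicts Lemma~\ref{Lem_touching}.
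\end{proof}

\subsection{Proof of Theorems~\ref{Thm_main} and \ref{Thm_split}}
Call a point of $X \setminus \RR$ an \emph{edge point} if it has a neighborhood that is the quotient of a smooth soliton on a ball in $\R \times \R^4$ by a group $\Gamma$ as in Theorem~\ref{Thm_main}.
The edge points form a 1-manifold.
Its components are fixed sets of isometries in the local covers, so they are geodesics.

\begin{Proposition} \label{Prop_arc}
For every compact $K \subset X$ there is a $\delta_0 > 0$ with the following property.
Let $a \neq b$ be singular points in $K$ with $\ell := \dist(a,b) < \delta_0$ and
\[ \Theta(p,0) - \Theta(p, \ell/\delta_0) < \delta_0 \qquad \text{for} \quad p = a, b. \]
Then $a$ and $b$ are joined by an open arc $\gamma$ of edge points.
Moreover, if $q \in \gamma$, then every singular point in $B(q, \delta_0 D(q))$ lies on $\gamma$.
\end{Proposition}

\begin{proof}
A sequence of counterexamples with $\delta_0 \to 0$ satisfies (\ref{eq_pinching}).
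Fix a large $i$.
By Proposition~\ref{Prop_chains} we can apply Proposition~\ref{Prop_background} with $\kappa \to 0$.
The backgrounds subconverge to a smooth invariant pair on $\Omega_0 := \{ 0 < y < \bar\ell, \ r < c \, d(y) \}$.
By assertion (c), the embeddings of the necks converge to an embedding of $(\Omega_0 \setminus \{ r = 0 \})/\Gamma$ into $\RR$ that preserves the metric and the potential.

By assertion (b), this embedding extends continuously to the axis, and the cores converge to the image $\gamma$ of the axis.
The curve $\gamma$ tends to $a$ and $b$ at its ends, and the image of $\Omega_0$ contains $B(q, c' D(q))$ for all $q \in \gamma$.
The points of $\gamma$ satisfy $\Theta(\cdot, 0) \leq \theta + \eta < 1$, so they are singular.
Since $X$ is the completion of $\RR$, the extended map identifies $\Omega_0/\Gamma$ with an open subset of $X$.
Undoing the conformal change gives a smooth soliton on $\Omega_0$.
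As $c'$ does not depend on $i$, we obtain a contradiction for large $i$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{Thm_main} and \ref{Thm_split}]
Let $Z$ be the set of singular points that are not edge points.
It is closed, and it remains to show that it is countable.
Fix a compact set $K$ and let $\delta_0$ be as in Proposition~\ref{Prop_arc}.
Then $Z \cap K$ is the union of the sets
\[ Z_j := \{ p \in Z \cap K \; : \; \Theta(p,0) - \Theta(p,1/j) < \delta_0 \}, \qquad j \geq 1. \]
It suffices to show that each point $a \in Z_j$ is isolated in $Z_j$.

Suppose that $b_k \to a$ for distinct points $b_k \in Z_j \setminus \{ a \}$.
For large $k$, Proposition~\ref{Prop_arc} gives an arc $\gamma_k$ from $a$ to $b_k$.
Its endpoints are not edge points, so $\gamma_k$ is a full component of the 1-manifold of edge points.
As the $b_k$ are distinct, these arcs are pairwise disjoint.
Take any finite number of them.
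For small $s$, each contains a point $q$ with $D(q) = \dist(q,a) = s$.
By the last assertion of Proposition~\ref{Prop_arc}, these points are $\delta_0 s$-separated.
The volume bounds on $X$ limit the number of such points in terms of $K$ and $\delta_0$.
This is a contradiction.
\end{proof}

\end{document}
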